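# An Anderson–Brown–Peterson splitting of K(2)-local string bordism

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the additive homotopy type of $L_{K(2)}MString$ at the primes 2 and 3, and we show that the Ando–Hopkins–Rezk orientation has a unital section $K(2)$-locally. At the prime 2, the spectrum is a sum of explicit suspensions of $TMF$, $TMF_0(3)$ and $TMF_0(5)$.

## 1. Introduction

Anderson, Brown and Peterson split 2-local spin bordism into covers of $KO$ and Eilenberg–Mac Lane spectra [ABP]. A longstanding conjecture predicts a similar splitting of $MString$ into variants of $tmf$, whose first projection is the orientation $\sigma\colon MString\to tmf$ of [AHR]. See [MR, §7] and the introductions to [LO] and [T]. We settle the $K(2)$-local form of this problem.

### Previous results

- The map $\sigma$ is onto on homotopy groups (Hopkins–Mahowald; Devalapurkar [D1]). Devalapurkar reduced the existence of a 2-local section to several open conjectures [D2].
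- The $K(1)$-local problem reduces to spin bordism [L1].
- After smashing with a finite complex of type 0, both $MString_{(3)}$ and $MU\langle6\rangle_{(2)}$ become sums of suspensions of $BP$ (Hovey–Ravenel [HR]). At $p\ge5$, $MString$ is itself such a sum.
- $K(2)$-locally at 2, $MString$ becomes a sum of Morava $E$-theories after smashing with a periodic form of Ravenel's spectrum $T(2)$ (Laures–Schuster [LS]).
- The best result I know is Tokic's [T]. At $p=2$ he finds a subgroup $H$ of index 4 in the Morava stabilizer group such that $E^{hH}\otimes MString$ is $K(2)$-locally a sum of shifts of $TMF_0(3)$, and $E^{hH}\otimes\sigma$ has a unital section.

Tokic leaves open whether $\sigma$ itself has a $K(2)$-local section, and how $L_{K(2)}MString$ itself decomposes. We answer both questions. We also treat $p=3$, where [T] reports work in progress by Lorman, McTague and Ravenel.

### New results

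Let $E$ be Morava $E$-theory of height 2. Put
$$W=L_{K(2)}\bigoplus_{\mathbb N}\big(E^{hC_2}\oplus E^{hC_4}\oplus E^{hQ_8}\big)\quad(p=2),\qquad W=L_{K(2)}\bigoplus_{\mathbb N}\big(E^{hC_2}\oplus E^{hC_6}\big)\quad(p=3).$$

**Theorem A.** *For $p=2,3$ there is an equivalence of spectra*
$$(\sigma,w)\colon L_{K(2)}MString\xrightarrow{\ \simeq\ }L_{K(2)}tmf\oplus W$$
*taking $1$ to $(1,0)$. In particular, $\sigma$ has a unital section $K(2)$-locally. There is also an equivalence $L_{K(2)}MString\simeq W$.*

**Corollary B.** *At $p=2$, $MString$ is $K(2)$-locally equivalent to a countably infinite sum of copies of*
$$\bigoplus_{i=0}^{2}\Sigma^{64i}TMF\ \oplus\ TMF_0(5)\ \oplus\ \bigoplus_{i=0}^{2}\Sigma^{16i}TMF_0(3).$$

**Corollary C.** *Let $X$ be a finite complex of type 2 at $p=2$ or $3$, with $v_2$-self map $v$. Then $v^{-1}MString_*(X)\cong W_*(X)$.*

The method also shows that the string analogue of the Hopkins–Hovey theorem [HH] is false.

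**Proposition D.** *For some finite spectrum $X$, the map $MString_*(X)\otimes_{MString_*}TMF_*\to TMF_*(X)$ is not injective.*

The equivalences above are additive and depend on choices. The connective 2-local conjecture is not proved here.

### Method

Debray and Yu [DY] use the equivalence $MString^h\simeq MString\wedge MU$, for Devalapurkar's string$^h$ bordism, to build orientations by smashing a string orientation with a complex or Real one.

The ring $E\otimes MString$ likewise carries both orientations, and we use it to study $MString$ itself. The stabilizer group fixes the string orientation of this ring and moves its complex orientation. Comparing the two forces all inertia groups to be finite (§3). The Real orientation of $E$ supplies enough homotopy fixed points to show that $E\otimes MString$ is a permutation $E$-module for a certain finite group (§4). These two facts determine the stabilizer group action (§5), and from it the spectrum (§6).

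## 2. Preliminaries

Through §6, all spectra, sums and smash products are $K(2)$-local, and $p\in\{2,3\}$.

Let $k=\mathbb F_{p^2}$. Let $C$ be the curve $y^2+y=x^3$ if $p=2$, and $y^2=x^3-x$ if $p=3$. Let $\mathcal O=\operatorname{End}(\widehat C)$. This is the maximal order in the quaternion division algebra over $\mathbb Q_p$, and the Frobenius $\Pi$ is a uniformizer. Put
$$S=\mathcal O^\times,\qquad G=S\rtimes\operatorname{Gal}(k/\mathbb F_p),\qquad F=\operatorname{Aut}(C)\rtimes\operatorname{Gal}(k/\mathbb F_p),\qquad Z=\{\pm1\}.$$
For $j\ge2$, the subgroup $N_j=1+p^j\mathcal O$ is open, normal in $G$, and torsion-free.

Let $P\le\operatorname{Aut}(C)$ be the subgroup that acts on $x$ by translations, and let $P_0$ be its Sylow $p$-subgroup. Thus $P=Q_8$ if $p=2$, and $P=C_6$ if $p=3$. The group $V=P/Z$ acts by $x\mapsto x+a$ for $a\in\mathbb F_q$, where $q=4$ or $3$ respectively. The three copies of $C_4$ in $Q_8$ are conjugate in $F$, so
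$$W\simeq\bigoplus_{\mathbb N}\ \bigoplus_{Z\le H\le P}E^{hH}.$$

Take $E=E(k,\widehat C)$, with maximal ideal $\mathfrak m\subset E_0$, and let $K=E/\mathfrak m$. Fix a coordinate $t$ on the formal group, write $\dotplus$ for formal addition, and put $z=t\cdot[-1](t)$. Then $k[[t]]^Z=k[[z]]=k[[1/x]]$.

A *$G$-module* is a $k$-vector space with a semilinear $G$-action whose stabilizers are open. For closed $H\le G$, the functor $\operatorname{Coind}_H^G$ is right adjoint to restriction, and it preserves direct sums. Call a $G$-module *relatively injective* if it is a summand of some $\operatorname{Coind}_P^GN$. By adjunction, a monomorphism out of a relatively injective module splits over $G$ as soon as it splits over $P$.

### Quoted results

**(F1)** If $K_*X$ is even, then $\pi_*(E\otimes X)$ is even and pro-free, and $K_0X=\pi_0(E\otimes X)/\mathfrak m$ is a $G$-module [HoSt, §8].

For finite $H\le G$, the groups $K_*E^{hH}$ are even, and the multiplication $E\otimes E^{hH}\to E$ induces $K_0E^{hH}\cong\operatorname{Coind}_H^Gk$ [DH]. We have $tmf\simeq TMF\simeq E^{hF}$ [DFHH, Ch. 12]. The map $\pi_0E^{hS}\to k$ is onto [BG, §1]. Homotopy fixed points for finite groups commute with sums, by Tate vanishing [HoSa].

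**(F2)** The Hopf algebra $K_0K(\mathbb Z,3)$ is ind-étale. Its dual is the ring of functions on a one-dimensional formal group of height one [RW, JW]. Let $D$ be its image in $K_0BString$. Then $K_*BString$ is even, and
$$K_0BString\otimes_Dk\cong K_0BSpin.$$

For $p=2$ this is in [KLW] and is restated in [L2, §4]. For $p=3$, evenness holds because $BString$ is a retract of $BU\langle6\rangle$, whose homology is even [AHS]. The isomorphism then follows from the bar spectral sequence, since every module over an ind-étale algebra is flat.

**(F3)** We have $K^0BSpin=k[[p_1,p_2,\dots]]$. On a spin bundle that is a sum of complex line bundles $L_j$, the class $p_i$ is, up to sign, the $i$-th elementary symmetric function of the $z(L_j)$. For $p=2$ this is [L2, Theorem 1.2] reduced modulo $\mathfrak m$. For $p=3$ it is classical.

By (F3), the group scheme $\Gamma=\operatorname{Spec}K_0BSpin$ has points
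$$\Gamma(L)=1+zL[[z]]$$
for every $k$-algebra $L$. A series $f$ corresponds to the multiplicative characteristic class $\prod_jf(z(L_j))$. The group $\operatorname{Aut}(C)$ acts by substitution.

Put
$$R=MString,\qquad B=E\otimes R,\qquad A=\pi_0B/\mathfrak m=K_0R.$$
The Thom isomorphism for $\sigma\colon R\to E^{hF}$ gives an $F$-equivariant equivalence $B\simeq E\otimes BString_+$, which is multiplicative on homotopy groups. We use it to identify $A$ with the Hopf algebra $K_0BString$.

This identification is only $F$-equivariant. **The $G$-action on $A$ always means the action on $K_0R$.** The augmentation $\varepsilon\colon A\to k$ is adjoint to $\sigma_*\colon A\to\operatorname{Coind}_F^Gk$.

The group $P$ acts trivially on $D$. Indeed, the semilinear automorphism group of a height one formal group over $k$ is abelian, since it has the central subgroup $\mathbb Z_p^\times$ with cyclic quotient. On the other hand, $P\subset[F,F]$.

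### Three lemmas

Parts (a) and (b) of the first lemma are classical.

**Lemma 1.**

(a) *Every finite $p$-subgroup of $S$ is conjugate in $S$ to a subgroup of $P_0$.*

(b) *$\operatorname{Aut}(C)$ is a maximal finite subgroup of $S$.*

(c) *For $j\ge2$, every finite subgroup of $N_{j+3}P_0$ is conjugate into $P_0$ by an element of $N_j$.*

*Proof.* (a) Such a group is cyclic or generalized quaternion. Its elements generate fields of degree at most 2 over $\mathbb Q_p$, so it is isomorphic to a subgroup of $P_0$. By Skolem–Noether it is conjugate into $P_0$ in $\mathcal O[1/p]^\times=\Pi^{\mathbb Z}S$. Finally, $\Pi$ normalizes $P_0$.

(b) By (a), a finite subgroup containing $\operatorname{Aut}(C)$ meets $1+\Pi\mathcal O$ in $P_0$, and the quotient embeds in $k^\times$. This settles $p=2$. For $p=3$, a strictly larger group would contain an element of order 8. Its square would centralize $P_0$ and so lie in $\mathbb Q_3(\zeta_3)$, which has no element of order 4.

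(c) Let $H$ be the subgroup, and let $\pi\colon H\to P_0$ be the projection, which is injective. Since $|H|$ divides $p^3$, the element $u=|H|^{-1}\sum_h\pi(h)h^{-1}$ lies in $N_j$. It satisfies $\pi(h)u=uh$ for all $h\in H$. ∎

Suppose a group acts on a commutative ring. A *point* of the ring is a homomorphism $\chi$ to a field, and its *inertia group* is $I_\chi=\{g:\chi\circ g=\chi\}$.

**Lemma 2.** *Let a profinite group $U$ act with open stabilizers on a commutative $\mathbb F_p$-algebra $L$, and let $\mathcal F$ be a set of open subgroups. Suppose every inertia group has an orbit of size prime to $p$ on $U/U'$ for some $U'\in\mathcal F$. Then*
$$L^U=\sum_{U'\in\mathcal F}\operatorname{tr}_{U'}^U L^{U'}.$$

*Proof.* The right side is an ideal of $L^U$. Suppose it is proper. Since $L$ is integral over $L^U$, some point $\chi$ of $L$ kills it. Then $\sum_{g\in U/U'}\chi\circ g$ vanishes on $L^{U'}$ for every $U'\in\mathcal F$.

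Two homomorphisms from $L$ to a field that agree on $L^{U'}$ differ by an element of $U'$. This is [Bou, V, §2.2] for finite groups, and it follows for profinite groups by compactness. So two terms of the sum agree on $L^{U'}$ exactly when they lie in the same $I_\chi$-orbit on $U/U'$. By linear independence of characters, every such orbit has size divisible by $p$. This contradicts the hypothesis. ∎

A *permutation module* is a $kV$-module, of any dimension, with a $V$-stable basis. Put
$$M_0=\bigoplus_{V'\le V}k[V/V'],\qquad\Lambda=\operatorname{End}_{kV}(M_0),\qquad\Phi(M)=\operatorname{Hom}_{kV}(M_0,M).$$
The next lemma is standard in the theory of purity.

**Lemma 3.**

(a) *$M$ is a permutation module if and only if $\Phi(M)$ is flat over $\Lambda$. Hence summands and filtered colimits of permutation modules are permutation modules.*

(b) *The union of an increasing sequence of summands of a permutation module is a summand.*

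*Proof.* (a) The functor $\Phi$ preserves sums and filtered colimits. It is fully faithful because $kV$ is a summand of $M_0$. Flat modules over the finite-dimensional algebra $\Lambda$ are sums of indecomposable projectives [Ba]. These projectives are the modules $\Phi(k[V/V'])$, because $k[V/V']$ is indecomposable when $V$ is a $p$-group.

(b) Let $M_n\subset M$ be the summands and $M_\infty$ their union. By (a), $M/M_\infty=\operatorname{colim}M/M_n$ is a permutation module. The map $\Phi(M)\to\Phi(M/M_\infty)$ is a colimit of surjections and has projective target, so it splits. ∎

## 3. The inertia groups are finite

**Proposition 4.** *For every point $\chi\colon A\to\Omega$, the inertia group $I_\chi\le G$ is a finite subgroup of $S$.*

*Proof.* Since $\chi$ is injective on $k$, we have $I_\chi\le S$. It suffices to show that $I_\chi\cap N_2=1$.

As in [DY], smash the map $MString\to B$ with the complex orientation $MU\to E\to B$ determined by $t$. This gives a ring map $MString^h\to B$. A bundle that is both string and complex therefore has two Thom classes in $B$-cohomology.

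Consider the virtual bundle
$$\xi=(1-L_1)(1-L_2)(1-L_3)\quad\text{over}\quad Y=(\mathbb{CP}^\infty)^{\wedge3}.$$
It has a unique string structure, since $Y$ is 5-connected. The ratio of its string Thom class to its complex Thom class is the cubical structure of [AHS]. Applying $\chi$ to the coefficients of this ratio gives a series
$$f\in1+t_1t_2t_3\,\Omega[[t_1,t_2,t_3]].$$

Let $g\in I_\chi\cap N_2$. Modulo $\mathfrak m$, it sends $t$ to a strict automorphism $\gamma(t)=t\,h(t)$ of the formal group law, and $\gamma$ determines $g$. The element $g$ fixes the string Thom class, and it multiplies the complex Thom class of a line bundle by $h$. Hence
$$f(\gamma t,\gamma a,\gamma b)\,\frac{h(t\dotplus a)\,h(t\dotplus b)\,h(a\dotplus b)}{h(t)\,h(a)\,h(b)\,h(t\dotplus a\dotplus b)}=f(t,a,b).\tag{1}$$

Work in $\Omega((t))[a,b]/(a^2,b^2)$. Define $\wp\in\Omega((t))$ by
$$f(t,a,b)\,\frac{(t\dotplus a)(t\dotplus b)}{t\,(t\dotplus a\dotplus b)}=1+\wp(t)\,ab.$$
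Let $\partial$ be the invariant derivation with $\partial t=1+O(t)$. The fraction equals
$$1+\big((\partial t/t)^2-\partial^2t/t\big)ab,$$
and $f$ contributes only a power series to $\wp$. So $\wp=t^{-2}+O(t^{-1})$.

We also have $h(a)h(b)/h(a\dotplus b)=1+c\,ab$ for some $c\in k$. Equation (1) now gives
$$\wp(\gamma t)=\wp(t)+c.$$
Thus the $p$-th iterate of $\gamma$ fixes $\wp$, and therefore fixes the subfield $\Omega((1/\wp))$. The field $\Omega((t))$ has degree 2 over this subfield, so $g^{2p}=1$. Since $N_2$ is torsion-free, $g=1$. ∎

**Proposition 5.** *Every $G$-stable ideal of $A$, including $A$ itself, is relatively injective.*

*Proof.* Put $U_1=G$ and $U_j=N_jP_0$ for $j\ge2$. The groups $A^{U_j}$ form an inverse system under the transfers.

By Proposition 4 and Lemma 1(a), a Sylow $p$-subgroup of any inertia group fixes a point of $G/U_j$. By Lemma 2, the transfer $A^{U_j}\to A^G$ is therefore onto for every $j$.

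Now let $j\ge2$ and $l\ge j+3$. Apply Lemma 2 to $U_{j+3}$ and the subgroups $N_lH$, where $H\le U_{j+3}$ is finite. By Lemma 1(c), each $N_lH$ is conjugate in $U_j$ to a subgroup of $U_l$. Hence
$$\operatorname{tr}_{U_{j+3}}^{U_j}A^{U_{j+3}}=\sum_H\operatorname{tr}_{N_lH}^{U_j}A^{N_lH}\subset\operatorname{tr}_{U_l}^{U_j}A^{U_l}.$$

So the inverse system is Mittag-Leffler, and $1\in A^G$ lifts to a compatible sequence $a_j\in A^{U_j}$. Sending the characteristic function of $gU_j$ to $ga_j$ defines an additive $G$-equivariant map on locally constant functions,
$$\mu\colon\operatorname{Map}(G/P_0,\mathbb F_p)\to A,\qquad\mu(1)=1.$$

Let $J$ be a $G$-stable ideal. Then $\operatorname{Coind}_P^GJ\cong\operatorname{Map}(G/P,\mathbb F_p)\otimes_{\mathbb F_p}J$, with the diagonal action. The map $\phi\otimes m\mapsto\mu(\phi)m$ is a retraction of $m\mapsto1\otimes m$. ∎

## 4. The action of $P$

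For $H'\le H\le P$ there are two transfers $\pi_0B^{hH'}\to\pi_0B^{hH}$, coming from the additive and multiplicative $E_\infty$-structures on $\Omega^\infty B$. In $A$ they become the sum and the product over $H/H'$. We call the second one the *norm*.

**Proposition 6.** *The map $\pi_0B^{hZ}\to A$ is onto. In particular, $Z$ acts trivially on $A$.*

Real orientations are used for a similar purpose, in cohomology, in [LO].

*Proof.* The image $A'$ is a $k$-subalgebra of $A$.

*Step 1: $A'$ contains $D$.* If $p=3$, then $A'=A^Z$, which contains $D$. If $p=2$, every element of $D$ is the square of a $Z$-invariant element, and so is a norm from the trivial group.

*Step 2: $A'$ contains the images of $K_0Y$ under the two maps $\pm\xi\colon Y\to BString$.* Let $Z$ act on $Y$ by complex conjugation. Since $\xi$ is a reduced Real virtual bundle, its underlying real bundle descends to the pointed homotopy orbit space $Y_{hZ}$. This space is 5-connected, so the descended bundle is string. Thus $\pm\xi$ induce $Z$-equivariant maps
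$$E\otimes Y\to E\otimes BString_+\simeq B,$$
where $Z$ acts diagonally on the source.

It remains to see that $\pi_0(E\otimes Y)$ has a topological basis that lifts to $\pi_0(E\otimes Y)^{hZ}$. For $p=3$ this holds because the diagonal action on $\pi_0$ is trivial and 2 is invertible.

For $p=2$, the spectrum $E$ with its $Z$-action is Real oriented [HaSh, Theorem 1.1]. So $E\otimes Y$ is equivariantly a sum of modules $\Sigma^{i\rho}E$, where $\rho$ is the regular representation of $Z$. The class $\bar v_2$ in degree $3\rho$ is invertible. So is the norm of a unit of $\pi_2E$, which lies in degree $2\rho$. Hence $\Sigma^\rho E\simeq E$ equivariantly, which gives the required basis.

*Step 3: these elements generate $A$.* They generate a Hopf subalgebra $A''$. A commutative Hopf algebra over a field is faithfully flat over each Hopf subalgebra. So it suffices to show that $\operatorname{Spec}A\to\operatorname{Spec}A''$ has trivial kernel.

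By (F2), an $L$-point of this kernel is a series $f\in\Gamma(L)$ whose characteristic class is $1$ on $\xi$. Put $\phi(t)=f(z(t))$. On $(\mathbb{CP}^\infty)^3$, the bundle $\xi$ is a difference of two spin bundles that are sums of line bundles. So the condition reads
$$\phi(t_1\dotplus t_2)\,\phi(t_1\dotplus t_3)\,\phi(t_2\dotplus t_3)=\phi(t_1)\,\phi(t_2)\,\phi(t_3)\,\phi(t_1\dotplus t_2\dotplus t_3).$$
This says that $\beta(t_1,t_2)=\phi(t_1\dotplus t_2)/\phi(t_1)\phi(t_2)$ is bimultiplicative. Therefore
$$\beta(t_1,[p^n]t_2)=\beta([p^n]t_1,t_2)\equiv1\pmod{t_1^{p^{2n}}}.$$

Substituting a nonzero series in $tk[[t]]$ is an injective operation over any $k$-algebra. So $\beta\equiv1$ modulo $t_1^{p^{2n}}$ for every $n$, and $\phi$ is a homomorphism. Since $\phi$ is also even,
$$\phi([2]t)=\phi(t)\,\phi([-1]t)=1.$$
Hence $\phi=1$. ∎

**Proposition 7.**

(a) *$A$ is a permutation $kV$-module.*

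(b) *For $Z\le H\le P$, the map $\pi_0B^{hH}\to A^H$ is onto.*

*Proof.* The functions $1/(x-a)$, for $a\in\mathbb F_q$, span the space $\{r(x)/(x^q-x):\deg r<q\}$. This space has a basis whose $z$-adic valuations are $1,\dots,q$. So the functions
$$\frac1{(x-a)(x^q-x)^j},\qquad a\in\mathbb F_q,\ j\ge0,$$
form a topological basis of $zk[[z]]$, and $V$ permutes them freely. (This is an instance of the known normal basis phenomenon for weakly ramified extensions.) Consequently, **the ring $k[\Gamma]=K_0BSpin$ is polynomial on a free $V$-set.**

Let $\mathfrak n$ be a maximal ideal of $D$. Since $D$ is ind-étale, $D_{\mathfrak n}$ is a field and $A_{\mathfrak n}=A/\mathfrak nA$. For each $V'\le V$, one of two cases occurs.

- **Case (i).** $V'$ fixes a point $\chi\colon A_{\mathfrak n}\to\Omega$. By (F2), $\Gamma$ is the kernel of $\operatorname{Spec}A\to\operatorname{Spec}D$. Translation by $\chi$ therefore gives a $V'$-equivariant isomorphism of algebras $A_{\mathfrak n}\otimes_{D_{\mathfrak n}}\Omega\cong k[\Gamma]\otimes_k\Omega$.
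- **Case (ii).** $V'$ fixes no point. By Lemma 2, the element $1\in A_{\mathfrak n}$ is a sum of transfers from proper subgroups of $V'$.

(a) Take $V'=V$. In case (i), $A_{\mathfrak n}$ is a summand of $k[\Gamma]\otimes\Omega$, which is a permutation module because $V$ permutes the monomials.

In case (ii), Higman's criterion shows that $A_{\mathfrak n}$ is a summand of a sum of modules induced from proper subgroups of $V$. These subgroups are trivial or, when $p=2$, of order 2. Every module over such a group is a permutation module.

In both cases $\Phi(A)_{\mathfrak n}=\Phi(A_{\mathfrak n})$ is flat over $\Lambda$. So each $D$-module $\operatorname{Tor}_1^\Lambda(\Phi(A),N)$ vanishes at every maximal ideal, and is therefore zero. Lemma 3(a) now applies.

(b) Take $V'=H/Z$, and write $N(a)=\prod_{v\in V'}va$. We claim that
$$\operatorname{Br}(A)=A^{V'}\Big/\sum_{V''<V'}\operatorname{tr}_{V''}^{V'}A^{V''}$$
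is generated as a $D$-module by the classes $N(a)$, $a\in A$. This may be checked after localizing at each $\mathfrak n$ and extending the field $D_{\mathfrak n}$.

In case (ii) the localization is zero. In case (i), after extension to $\Omega$, it is spanned by the invariant monomials. Each of these is the norm of a monomial, since the variables are permuted freely. Moreover, for $\lambda_i\in\Omega$ and $a_i\in A_{\mathfrak n}$,
$$N\Big(\sum\lambda_ia_i\Big)\equiv\sum\lambda_i^{|V'|}N(a_i)$$
modulo transfers from proper subgroups. This proves the claim.

The ring $D$ is perfect, so $d\,N(a)=N(d^{1/|V'|}a)$ for $d\in D$. Thus every element of $A^H$ is a sum of norms and of transfers from smaller subgroups containing $Z$. The norms lift to $\pi_0B^{hH}$ by Proposition 6. The transfers lift by induction on $|H|$. ∎

## 5. The $G$-module $A$

Let $\mathcal U$ be the $P$-set with countably infinitely many orbits $P/H$ for each $Z\le H\le P$. Put
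$$\mathbf M=\operatorname{Coind}_P^Gk[\mathcal U]\cong\bigoplus_{\mathbb N}\ \bigoplus_{Z\le H\le P}\operatorname{Coind}_H^Gk.$$

**Proposition 8.** *The map $\sigma_*\colon A\to K_0tmf$ is a split surjection of $G$-modules. Both its kernel $J$ and $A$ itself are isomorphic to $\mathbf M$.*

*Proof.* Let $\chi\colon A\to k'$ be a surjective ring map onto a finite field, and let $G_\chi$ be the stabilizer of its kernel. This group acts on $k'$ with kernel $I_\chi$, so it is finite by Proposition 4. By adjunction, $\chi$ gives a map of rings and of $G$-modules
$$r_\chi\colon A\to Q_\chi=\operatorname{Coind}_{G_\chi}^Gk'.$$
For the augmentation, Lemma 1(b) gives $I_\varepsilon=\operatorname{Aut}(C)$. Hence $G_\varepsilon=F$ and $r_\varepsilon=\sigma_*$.

*Step 1: if the fields of $\chi_0,\dots,\chi_n$ have distinct cardinalities, then $A\to Q=\prod_iQ_{\chi_i}$ is a split surjection of $G$-modules.*

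The ring $Q$ is ind-étale over $\mathbb F_p$. The $\overline{\mathbb F}_p$-points of $Q_\chi$ are the pairs $(\tau\colon k'\to\overline{\mathbb F}_p,\ g\in G)$, taken modulo $G_\chi$. They restrict to distinct points $\tau\chi g$ of $A$. Points coming from different factors $Q_{\chi_i}$ restrict to maps whose images have different cardinalities. So the image of $A$ separates the $\overline{\mathbb F}_p$-points of $Q$, and therefore equals $Q$.

Next, $Q$ is a filtered union of finite étale $k$-algebras with $V$-action. Each of these becomes a permutation module after extension to $\bar k$. By Lemma 3(a), $Q$ is a permutation module.

Let $V'\le V$. Since $Q$ is perfect, any element of $Q^{V'}$ has the form $e^{|V'|}$ with $e\in Q^{V'}$. If $a\in A$ lifts $e$, then $\prod_{v\in V'}va$ is an invariant lift of $e^{|V'|}$. So a permutation basis of $Q$ can be lifted equivariantly, and $A\to Q$ splits over $P$. Its kernel is relatively injective by Proposition 5, so it splits over $G$.

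*Step 2: for each $Z\le H\le P$, there are points $\chi$ with arbitrarily large $k'$ such that $Q_\chi$ is a nonzero finite sum of copies of $\operatorname{Coind}_H^Gk$.*

Put $z_H=\prod_{v\in H/Z}v(z)$. The series $1+\sum_{i\ge1}c_iz_H^i$ is an $H$-invariant point of $\Gamma$. It defines an $H$-invariant surjection
$$\theta\colon A\to k[\Gamma]\to k[c_1,c_2,\dots].$$

Suppose $g\in G$ satisfies $\theta g=\theta$. Setting all $c_i=0$ shows that $g\in I_\varepsilon=\operatorname{Aut}(C)$. So $g$ acts on $\Gamma$ by substitution, and it fixes $z_H$. The group $\operatorname{Aut}(C)/Z$ acts faithfully on $k((z))$, which has degree $|H/Z|$ over $k((z_H))$. Hence $g\in H$.

Thus for each $g$ in the compact set $G\setminus N_2H$ there is an $a\in A$ with $\theta(ga-a)\ne0$. For fixed $a$, this polynomial is locally constant in $g$, so finitely many such polynomials suffice to cover the whole set. Let $\Theta\neq0$ be their product.

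Let $\chi$ be any specialization of $\theta$ at which $\Theta$ does not vanish. Then $H\le I_\chi\le N_2H$. Since $I_\chi\cap N_2=1$, we get $I_\chi=H$.

Choose $\chi$ as follows. Send the variables occurring in $\Theta$ into a finite field, with $\Theta\ne0$. Send one further variable to a generator of a finite extension $k'$ of that field, and send the remaining variables to zero. We may take $[k':k]$ arbitrarily large and divisible by $|G/N_2|$.

The finite group $G_\chi$ embeds in $G/N_2$. So its fixed field in $k'$ has even degree over $\mathbb F_p$, and therefore contains $k$. By the normal basis theorem, $k'$ is a free $k[G_\chi/H]$-module. This proves Step 2.

*Step 3: $\mathbf M$ is a summand of $J$.*

Take $\chi_0=\varepsilon$. By Step 1, $\sigma_*$ is split surjective. By Step 2, choose $\chi_1,\chi_2,\dots$ so that the fields of $\chi_0,\chi_1,\dots$ strictly increase in size and each $H$ occurs infinitely often. Then $\bigoplus_{n\ge1}Q_{\chi_n}\cong\mathbf M$.

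Step 1 gives $G$-maps $s_n\colon Q_{\chi_n}\to A$ with
$$r_{\chi_n}s_n=1,\qquad r_{\chi_i}s_n=0\quad(0\le i<n).$$
Together they define a map $s\colon\mathbf M\to J\subset A$. On the first $n$ summands, $s$ is a split injection into $A$, because the matrix $(r_{\chi_i}s_j)_{1\le i,j\le n}$ is unitriangular.

By Proposition 7(a) and Lemma 3(b), $s\colon\mathbf M\to A$ is a split injection over $P$. Since $\mathbf M$ is relatively injective, it splits over $G$. So $\mathbf M$ is a summand of $A$, and hence of $J$.

*Step 4: conclusion.*

By Proposition 5, $A$ is a summand of $\operatorname{Coind}_P^GA$. The latter is a summand of $\mathbf M$, since $A$ is a permutation module of countable dimension. So for $X=A$ or $X=J$, each of $X$ and $\mathbf M$ is a summand of the other.

We finish with Pełczyński's decomposition argument. Since $\mathbf M\cong\bigoplus_{\mathbb N}\mathbf M$ and $X$ is a summand of $\mathbf M$, we have $X\oplus\mathbf M\cong\mathbf M$. Since $\mathbf M\cong\mathbf M\oplus\mathbf M$ is a summand of $X$, we have $X\oplus\mathbf M\cong X$. ∎

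## 6. Proof of Theorem A

For a $P$-set $\mathcal B$, write $E[\mathcal B]=E\otimes\mathcal B_+$, with the diagonal action. By (F1),
$$W\simeq E[\mathcal U]^{hP},\qquad K_0W\cong\mathbf M.$$
Under this identification, the counit $\mathbf M\to k[\mathcal U]$ is induced by the natural map $E\otimes W\to E[\mathcal U]$.

**Claim.** *Every $G$-map $\psi\colon A\to\mathbf M$ is induced by a map of spectra $R\to W$.*

By Proposition 7(a), choose a $P$-stable basis $\mathcal B$ of $A$. By Proposition 7(b), each orbit representative $b$, with stabilizer $H_b$, lifts to $\pi_0B^{hH_b}$. These lifts define a $P$-equivariant $E$-linear map $E[\mathcal B]\to B$. It is an isomorphism modulo $\mathfrak m$ between pro-free modules, so it is an equivalence.

Let $\varphi\colon A\to k[\mathcal U]$ be the $P$-map adjoint to $\psi$. Each $\varphi(b)$ is a finite $k$-linear combination of $H_b$-orbit sums in $\mathcal U$. Orbit sums are transfers, and scalars lift by (F1). So $\varphi(b)$ lifts to $\pi_0E[\mathcal U]^{hH_b}$. This gives a $P$-equivariant $E$-linear map
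$$B\simeq E[\mathcal B]\to E[\mathcal U]$$
that reduces to $\varphi$ modulo $\mathfrak m$.

Let $w$ be the composite
$$R\to B^{hP}\to E[\mathcal U]^{hP}\simeq W.$$
Then $K_0w$ is a $G$-map whose composite with the counit is $\varphi$. Hence $K_0w=\psi$, which proves the claim.

Applying the claim to an isomorphism $A\cong\mathbf M$ from Proposition 8 gives $R\simeq W$. Applying it to a retraction $A\to J\cong\mathbf M$ gives a map $w$ such that
$$(\sigma,w)\colon R\to tmf\oplus W$$
is an isomorphism on $K$-homology, and hence an equivalence.

Finally, $W$ is a $tmf$-module, so the class $w(1)\in\pi_0W$ extends to a map $e\colon tmf\to W$. After replacing $w$ by $w-e\sigma$, the map $(\sigma,w)$ is still an equivalence, and it sends $1$ to $(1,0)$. The restriction of its inverse to $tmf$ is a unital section of $\sigma$. ∎

## 7. Consequences

**Proof of Corollary B.** We work $K(2)$-locally. If a finite subgroup $H\le G$ surjects onto the Galois group, then $E^{h(H\cap S)}$ is a sum of two copies of $E^{hH}$ [BG, §1]. The spectra $TMF$, $TMF_0(3)$ and $TMF_0(5)$ have the form $E^{hH}$ for such groups, with $H\cap S$ equal to $Q_8\rtimes C_3$, $C_2\times C_3$ and $C_4$ respectively [MR, BO].

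The spectra $E^{hQ_8}$ and $E^{hC_2}$ have units in degrees 64 and 16 respectively [DKLLW, HaSh]. Each of them splits into three eigenspectra for $C_3$. After projecting, we may take the unit to be an eigenvector.

Its eigenvalue is nontrivial, because $C_3$ acts faithfully on $\pi_2E/\mathfrak m$ and 3 divides neither 32 nor 8. So multiplication by the unit permutes the eigenspectra cyclically. Thus
$$E^{hQ_8}\simeq\bigoplus_{i=0}^2\Sigma^{64i}TMF^{\oplus2},\qquad E^{hC_4}\simeq TMF_0(5)^{\oplus2},\qquad E^{hC_2}\simeq\bigoplus_{i=0}^2\Sigma^{16i}TMF_0(3)^{\oplus2}.$$
Now apply Theorem A. ∎

**Proof of Corollary C.** Here smash products are not localized. The fiber of $v^{-1}X\to L_2X$ is $BP$-acyclic, by the localization theorem [Rav, Ch. 7]. By the Hovey–Ravenel splitting recalled in §1 and the thick subcategory theorem, this fiber is $MString$-acyclic if $p=3$ and $MU\langle6\rangle$-acyclic if $p=2$. Since $MString$ is an $MU\langle6\rangle$-module, it is $MString$-acyclic in both cases. Therefore
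$$MString\wedge v^{-1}X\simeq MString\wedge L_2X\simeq(L_{K(2)}MString)\wedge X\simeq W\wedge X.\qquad∎$$

**Proof of Proposition D.** Both sides commute with filtered colimits, so it suffices to show that the map is not injective for $X=K$. We have $MString_*(K)=A[u^{\pm1}]$, where $u$ is a $P_0$-invariant generator of $\pi_2E/\mathfrak m$.

Let $M$ be the module of indecomposables of $k[\Gamma]$. It is a nonzero free $kV$-module, so $M/M^V\ne0$. The square-zero extension $L=k\oplus M/M^V$ is a non-reduced quotient ring of $A$.

The image of $MString_*$ in $A[u^{\pm1}]$ is $P_0$-invariant. So the map $MString_*\to L[u^{\pm1}]$ factors as
$$MString_*\xrightarrow{\sigma}TMF_*\to k[u^{\pm1}]\subset L[u^{\pm1}].$$
Hence $A[u^{\pm1}]\to L[u^{\pm1}]$ factors through $MString_*(K)\otimes_{MString_*}TMF_*$.

If this tensor product injected into $TMF_*(K)$, then $J=\ker\sigma_*$ would map to zero in $L$. Then $L$ would be a quotient of the ind-étale ring $A/J=K_0tmf$, and so would be reduced. This is a contradiction. ∎
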